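\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

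\title{Stabilizer codes over mixed alphabets,\\ coarse-graining and bifurcation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A translation-invariant stabilizer code is said to bifurcate if, after coarse-graining, a circuit of finite depth splits it into a copy of itself and a second code, which in turn splits into copies of itself. Haah found this behaviour in the cubic code, and it has since been computed model by model. It is proved here, after one initial coarse-graining, for every three-dimensional topological Pauli stabilizer code, CSS or not, whose qudit dimensions are powers of one prime. The codes are treated as self-dual submodules over mixed alphabets, a description resembling that of $\Z_2\Z_4$-additive cyclic codes. Neither hypothesis can be dropped: the flow does not close on finitely many codes for a three-dimensional code on qubits and qutrits, nor for a four-dimensional code on qubits.
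\end{abstract}

\section{Introduction}

Let $\Lambda$ be the free abelian group on $x_1,\dots,x_d$, written multiplicatively, and let $R=\Z[\Lambda]$, with the involution $\bar\lambda=\lambda^{-1}$. For an abelian group $G$ we put $G[\Lambda]=G\otimes R$. If $M$ is an $R$-module, then $M^k$ is the direct sum of $k$ copies of $M$, and $M^{[m]}$ is the group $M$ with each $\lambda\in\Lambda$ acting as $\lambda^m$. We call $M^{[m]}$ the \emph{coarse-graining} of $M$ by $m$. We also write $\theta_k(x)=1+x+\dots+x^{k-1}$.

In \cite{BFT}, following \cite{ASA}, Borges, Fern\'andez-C\'ordoba and Ten-Valls regard a shift-invariant code with binary and quaternary coordinates as a module over the single ring $\Z_4[x]$. They study its dual through one polynomial-valued pairing, which vanishes exactly when a vector is orthogonal to every shift of another. Quantum codes over mixed alphabets have a similar description, with $R$ as the common ring. The polynomial description of quantum codes is due to Haah \cite{Haah13} for qudits of prime dimension, and was developed for other dimensions by Ruba and Yang \cite{RY}.

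Place qudits of dimensions $n_1,\dots,n_r$ at each site of $\Lambda$. Up to phases, the Pauli operators at one site form the group $P_0=(\Z_{n_1}\times\dots\times\Z_{n_r})^2$, and their commutators are given by
\[
(a\mid b)\cdot(a'\mid b')=\sum_{i=1}^r\frac{a_ib'_i-b_ia'_i}{n_i}\in\Q/\Z .
\]
Summing over the sites extends this product to $P=P_0[\Lambda]$, and we set
\[
u\circ v=\sum_{\lambda\in\Lambda}(u\cdot\lambda^{-1}v)\,\lambda\in(\Q/\Z)[\Lambda].
\]
In this paper a \emph{code} is an $R$-submodule $\cC\subseteq P$ equal to $\cC^\perp=\{v: u\circ v=0\mbox{ for all }u\in\cC\}$. These are the translation-invariant topological Pauli stabilizer codes, fracton codes included. A code is \emph{CSS} if it is generated by vectors of the forms $(a\mid0)$ and $(0\mid b)$. The \emph{stack} of two codes is their direct sum. The code $\cC^{[m]}$ is obtained by merging each cube of $m^d$ sites into one site.

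A group homomorphism $\xi$ defined on an $R$-module is \emph{local} if, for each $a$, we have $\xi(\lambda a)=0$ for all but finitely many $\lambda$. The \emph{charge module} $Q(\cC)$ consists of the local homomorphisms $\cC\to\Q/\Z$, modulo those of the form $u\mapsto u\cdot v$ with $v\in P$. It is a finitely generated $R$-module.

\begin{definition}
A \emph{move} is one of the following operations or its inverse.
\begin{enumerate}
\item A \emph{shift} translates the $i$th qudit of every site by a fixed $\lambda\in\Lambda$.
\item A \emph{reduction} replaces $\cC\subseteq P$ by $\cC/I\subseteq I^\perp/I$, where $I=I_0[\Lambda]\subseteq\cC$ for a subgroup $I_0\subseteq P_0$. Here $I_0^\perp/I_0$ is identified with the Pauli group modulo phases of a set of qudits, in any way that preserves the product.
\end{enumerate}
Two codes are \emph{equivalent}, $\cC\approx\cC'$, if for some $m$ the codes $\cC^{[m]}$ and $\cC'^{[m]}$ are joined by finitely many moves.
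\end{definition}

The same $m$ is used on both sides, so an equivalence does not change the scale. The coarse-graining of a move is a sequence of moves. Hence $\approx$ is an equivalence relation which respects stacks and coarse-graining. Reductions include the on-site Clifford gates and the removal of qudits in product stabilizer states.

\begin{proposition}\label{circuits}
Moves preserve the charge module. If $\cC\approx\cC'$, then the stabilizer states of $\cC$ and $\cC'$, for any periodic choices of phases, are related by a periodic circuit of finite depth and range, with ancillas that start and end in product states.
\end{proposition}
\begin{proof}
A shift clearly preserves $Q(\cC)$. In a reduction, every local homomorphism on $I$ is given by an element of $P$. So $Q(\cC)$ consists of the local homomorphisms that vanish on $I$, modulo those given by $I^\perp$, and this is $Q(\cC/I)$.

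A shift is performed by two layers of swaps with ancillas. A joint eigenspace of $I_0$ at one site carries an irreducible representation of the Pauli group of $I_0^\perp/I_0$. It is therefore the image of an isometry $J$ from the space of the new qudits, and an on-site gate with $J\psi\otimes|0\rangle\mapsto|0\rangle\otimes\psi$ performs the reduction.

After coarse-graining, two periodic choices of phases differ by a character $\chi$ of $\cC$ that vanishes on $\mathfrak a\cC$, where $\mathfrak a=(x_1-1,\dots,x_d-1)$. By the Artin--Rees lemma, $\cC\cap\mathfrak a^kP\subseteq\mathfrak a\cC$ for some $k$. Thus $\chi$ extends to the finite group $P/\mathfrak a^kP$, and a periodic product of one-qudit Pauli operators realizes it.
\end{proof}

Entanglement renormalization compares $\cC^{[m]}$ with $\cC$. The toric code is a fixed point \cite{AV}, and two-dimensional codes on qudits of prime dimension become stacks of toric codes after coarse-graining \cite{Haah21}. In \cite{Haah14}, Haah showed that his three-dimensional cubic code $\cA$ behaves differently: there is a second code $\cB$ with
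\begin{equation}\label{haah}
\cA^{[2]}\approx\cA\oplus\cB,\qquad \cB^{[2]}\approx\cB\oplus\cB .
\end{equation}
Because the flow closes on two codes, the state has an exact scale-invariant branching tensor network in the sense of \cite{EV}. Swingle and McGreevy \cite{SM} proposed relations of this kind as a general description of gapped phases. The X-cube model obeys one, with layers of toric codes in the role of $\cB$ \cite{SSWC}. Dua, Sarkar, Williamson and Cheng \cite{DSWC} computed the flows of a wide range of models, and based on them a conjectural classification of three-dimensional codes.

Say that $\cC$ is of \emph{finite type} if there are an integer $m\ge2$ and a finite set of codes, containing some $\cC^{[n]}$, such that the coarse-graining by $m$ of each member is equivalent to a stack of members. The question left by these computations is whether every three-dimensional code is of finite type. For CSS codes, equivalence has recently been expressed through algebraic data of the excitations \cite{Song,Fusion}, and codes with mobile excitations are classified up to gapped interfaces in \cite{YY}. As far as we know, the question has remained open even for qubits. Theorem~\ref{main} answers it: when all $n_i$ are powers of one prime, two codes always suffice, as in (\ref{haah}). Proposition~\ref{counter} shows that the answer is negative for two primes, and also in dimension four.

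Several ingredients have a history. The role of the Frobenius map was noticed in \cite{Haah14}, and Lemma~\ref{curve} is related to the finite $F$-representation type \cite{SVdB} of one-dimensional rings \cite{Shibuta}. The passage from qudits to symplectic lattices is that of \cite{GKP}. Witt groups were connected with three-dimensional Clifford automata and invertible codes in \cite{HaahQCA,GS}. Lemma~\ref{hermite} is a function field version of the finiteness results of \cite{BKW}.

\section{Three-dimensional stabilizer codes}

Throughout this section $d=3$ and $p$ is a fixed prime. Modules are finitely generated. The ring $R$ is regular of dimension $4$, and projective modules over $R$ and $R[1/p]$ are stably free \cite[Ch.~XII]{Bass}.

\subsection{Lattices and equivalences}

Let $M^*$ be the module of local homomorphisms $M\to\Z$. It is $\Hom_R(M,R)$ with the action twisted by the involution, and $(M^*)^{[m]}=(M^{[m]})^*$. A \emph{pairing} on $M$ is a biadditive, $\Lambda$-invariant map $\psi:M\times M\to\Z$ which is local in each variable. We identify it with the $R$-linear map $b\mapsto\psi(\cdot,b)$ from $M$ to $M^*$. Put $\psi^T(a,b)=\psi(b,a)$, and call $\psi$ \emph{skew} if $\psi^T=-\psi$. A \emph{self-dual module} is a module $M$ with a skew pairing that is an isomorphism $M\to M^*$. Orthogonal sums are written with $\perp$.

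For a reflexive module $D$ and a skew pairing $\eta$ on $D^*$, let $H(D,\eta)$ be the self-dual module $D\oplus D^*$ with the pairing
\[
\big((a,\xi),(b,\zeta)\big)\longmapsto\zeta(a)-\xi(b)+\eta(\xi,\zeta).
\]
We call $H(D)=H(D,0)$ \emph{hyperbolic}.

\begin{lemma}\label{hyp}
\begin{enumerate}
\item $H(D,\eta+\psi-\psi^T)\cong H(D,\eta)$ for every pairing $\psi$ on $D^*$.
\item $H(D,\eta)\perp H(D,\eta)\cong H(D)\perp H(D,\eta)$.
\item Every skew pairing on a projective module has the form $\psi-\psi^T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $\psi(\xi,\zeta)=\zeta(\kappa\xi)$ with $\kappa:D^*\to D$, and use $(a,\xi)\mapsto(a+\kappa\xi,\xi)$. For (2), substitute $(\xi_1,\xi_1+\xi_2)$ for $(\xi_1,\xi_2)$ and make the contragredient substitution in $D^2$. Then $\eta\perp\eta$ becomes $(0\perp\eta)+\psi-\psi^T$ with $\psi=\eta(\xi_1,\zeta_1+\zeta_2)$, and (1) applies. For (3), extend the pairing by zero to a free module. Its matrix over $R$ is skew-hermitian, and a diagonal entry $f=-\bar f$ has no constant term, so that $f=g-\bar g$.
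\end{proof}

Let $V_r=\Q\otimes H(R^r)=\Q^{2r}[\Lambda]$, with the standard symplectic basis $e_i,f_i$. A \emph{lattice} is an $R$-submodule $M\subset V_r$ which spans $V_r$ over $\Q$ and is self-dual for the restricted pairing. Equivalently, $M=M^\#$, where $M^\#$ is the set of vectors that pair integrally with $M$.

A lattice $M$ contains $N=N_0[\Lambda]$ for some subgroup $N_0\cong\Z^{2r}$ of $\Q^{2r}$. The pairing modulo $\Z$ makes $N^\#/N$ the module $P$ of a system of qudits, and
\[
\cC(M)=M/N\subseteq N^\#/N
\]
is a code. If $N'_0\subseteq N_0$, the two codes differ by the reduction with $I_0=N_0/N_0'$. Hence $\cC(M)$ is defined up to moves. The construction respects sums and coarse-graining, and $\cC(H(R^r))$ is the code $0$ with no qudits.

Every code arises in this way. Indeed, let $N_0$ be generated by the vectors $e_i$ and $n_if_i$. Then $N^\#/N=P$, and the inverse image of $\cC$ in $N^\#$ is a lattice because $\cC=\cC^\perp$. When the $n_i$ are powers of $p$, this lattice becomes free after inverting $p$.

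We use the following facts on the Wall groups $L_n=L^h_n$, $n\in\Z/4\Z$, for $S=\Z$ and $S=\Q$ (see \cite[\S\S5, 6, 13A, 17D]{Wall} and \cite{Ran73,Ran92}).
\begin{itemize}
\item Two nonsingular $(-1)$-quadratic forms on free $S[\Lambda]$-modules have the same class in $L_2(S[\Lambda])$ if and only if they are isometric after hyperbolic forms are added.
\item $L_3(S[\Lambda])$ is the stable group of automorphisms of hyperbolic $(-1)$-quadratic forms, modulo the subgroup generated by the block triangular automorphisms and $(e_1,f_1)\mapsto(f_1,-e_1)$. Composition and orthogonal sum both induce its addition.
\item $L_n(S[\Lambda])=\bigoplus_{i=0}^3L_{n-i}(S)^{\binom3i}$, naturally in $S$. The summand with $i=3$ is embedded by the product with the $3$-torus.
\item For $n=0,1,2,3$, the groups $L_n(\Z)$ are $\Z,0,\Z_2,0$, and the groups $L_n(\Q)$ are $W(\Q),0,0,0$. The generator of $L_0(\Z)$ has signature $8$, and the kernel of the signature on the Witt group $W(\Q)$ is torsion.
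\end{itemize}
Over $\Q[\Lambda]$, $(-1)$-quadratic forms are the same as skew-hermitian forms.

\begin{lemma}\label{elementary}
If $M\subset V_r$ is a lattice and $g$ is an isometry of $V_r$ of class $0$ in $L_3(\Q[\Lambda])$, then $\cC(gM)\approx\cC(M)$.
\end{lemma}
\begin{proof}
A constant symplectic matrix $g$ maps $M/N$ onto $gM/gN$, which is a reduction with $I_0=0$. The isometry $(e_i,f_i)\mapsto(\lambda e_i,\lambda f_i)$ gives a shift, if we take $N_0=n\Z^{2r}$. We may add copies of $H(R)$ to $M$, so it suffices to factor the block triangular isometries into these two kinds, coarse-graining when needed.

Such an isometry is a product of $\left(\begin{smallmatrix}a&0\\0&\bar a^{-T}\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, with $b$ hermitian. By the Bass--Heller--Swan theorem \cite[Ch.~XII]{Bass}, $a$ is stably a product of diagonal and elementary matrices whose entries are monomials $c\lambda$. The matrix $b$ is a sum of terms $cE_{ii}$, terms $c\lambda E_{ij}+c\bar\lambda E_{ji}$ with $i\ne j$, and terms $c(\lambda+\bar\lambda)E_{ii}$ with $\lambda\neq1$. A term of the last kind becomes a sum of terms of the second kind after coarse-graining by an $m$ for which $\lambda$ is not an $m$th power. Every remaining factor is a product of shifts and a constant matrix.
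\end{proof}

Two self-dual modules are \emph{similar}, $M\sim M'$, if $M\perp U\cong M'\perp U'$ for some projective self-dual modules $U$ and $U'$.

\begin{proposition}\label{similar}
Let $M$ and $M'$ be similar lattices. Then $\cC(M)\approx\cC(M')\oplus\cU$ for a code $\cU$ such that $\cU^{[m]}\approx\cU$ for all $m$ and $\cU^j\approx0$ for some $j\ge1$.
\end{proposition}
\begin{proof}
Let $-U$ be $U$ with the opposite pairing. The diagonal of $U\perp-U$ is isotropic, so this module has the form $H(U,\eta)$, and it is hyperbolic by Lemma~\ref{hyp}. Adding $-U$ and a further hyperbolic module, we get $M\perp H(R^s)\cong M'\perp U''$ with $U''$ free.

By Lemma~\ref{hyp}(3), $U''$ underlies a $(-1)$-quadratic form. Its class in $L_2(R)=L_2(\Z)\oplus L_0(\Z)^3$ vanishes over $\Q[\Lambda]$, because $M$ and $M'$ are lattices. Since $L_0(\Z)\to L_0(\Q)$ is injective, the class comes from $L_2(\Z)$. A nonsingular skew form over $\Z$ is hyperbolic, so $U''$ is stably hyperbolic as a self-dual module. After adding copies of $H(R)$ to both lattices, we may thus assume that $M'=gM$ for an isometry $g$ of $V_r$.

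For an isometry $h$ of $V_r$ put $\cU(h)=\cC(hH(R^r))$. Lemma~\ref{elementary}, applied to $g\perp g^{-1}$ and $M\perp H(R^r)$, gives $\cC(M)\approx\cC(M')\oplus\cU(g^{-1})$. By the same lemma, the equivalence class of $\cU(h)$ depends only on the class of $h$ in $L_3(\Q[\Lambda])=W(\Q)$, and it is additive in this class. It is trivial on the image of $L_3(R)$, since an integral isometry preserves $H(R^r)$. That image contains a class of signature $8$, so the quotient of $W(\Q)$ by it is torsion. Hence $\cU(h)$ has finite order.

Finally, $\cU(h)^{[m]}=\cU(h^{[m]})$. Every class in $L_3(\Q[\Lambda])$ is the product of a form over $\Q$ with the torus. Coarse-graining replaces the torus by its covering with $m$ sheets in each direction, which is again the standard oriented torus. So $h^{[m]}$ and $h$ have the same class.
\end{proof}

\subsection{Coarse-graining of modules}

Let $\cL$ be the following additive category. Its objects are the reflexive $R$-modules $M$ such that $M[1/p]$ is projective. Its morphisms $\sHom(M,M')$ are the $R$-linear maps, modulo those that factor through a free module. We write $M\simeq M'$ for isomorphism in $\cL$. This holds exactly when $M$ and $M'$ become isomorphic after free summands are added. Duality and coarse-graining act on $\cL$.

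A reflexive module is a second syzygy. So its localization at a prime of height $h$ has projective dimension at most $\max(h-2,0)$. Consequently, an object of $\cL$ is locally free outside finitely many curves and points of $\operatorname{Spec}\F_p[\Lambda]$. This is where the hypothesis $d=3$ is essential.

We begin with modules supported on such curves. The Hensel lifts of polynomials used for codes over $\Z_4$ are replaced here by lifts of smooth curves.

\begin{lemma}\label{curve}
Let $Q$ be an $R$-module of Krull dimension at most $1$, killed by $p^j$. There are a power $n$ of $p$, modules $G$ and $G_0$, and a map $G\to Q^{[n]}$ with finite kernel and cokernel, such that $G$ and $G_0$ are killed by $p^j$ and
\[
G_0^{[p]}\cong G_0^{\,p},\qquad G^{[p^k]}\cong G_k\oplus G_0^{N_k}\quad(k\ge1),
\]
where $N_k\to\infty$ and the $G_k$ lie in finitely many isomorphism classes.
\end{lemma}
\begin{proof}
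If $Q$ is finite, take $G=G_0=0$. Otherwise let $S\subset R$ be the complement of the union of the one-dimensional primes in the support of $Q$. The ring $\mathcal K=S^{-1}(R/\operatorname{Ann}Q)$ is Artinian, and its reduced quotient is a product $K=\prod K_i$ of function fields of curves over $\F_p$. Let $\cO=\prod\cO_i$ be the integral closure of the image of $R$ in $K$. It is finite over $R$ and smooth over $\F_p$.

A smooth affine scheme lifts along nilpotent extensions \cite[Exp.~III]{SGA}, so $\cO=\tO/p\tO$ for a smooth $\Z_{p^j}$-algebra $\tO=\prod\tO_i$. By smoothness, the Frobenius map of $\cO$ lifts to $\varphi:\tO\to\tO$, and the inclusion $\cO\to K$ lifts to $s:\tO\to\mathcal K$. The map $\varphi$ preserves each $\tO_i$. It is finite and flat of degree $p$, since this holds modulo $p$.

Choose units $\tilde x_1,\tilde x_2,\tilde x_3\in\tO$ over the images of $x_1,x_2,x_3$. Both $s(\tilde x_i)/x_i$ and $\varphi(\tilde x_i)/\tilde x_i^{\,p}$ are congruent to $1$ modulo a nilpotent ideal containing $p$, so their orders divide some power $n$ of $p$. Make $\tO$ a finite $R$-algebra by $x_i\mapsto y_i=\tilde x_i^{\,n}$. Then
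\begin{equation}\label{lift}
s(y_i)=x_i^n,\qquad \varphi(y_i)=y_i^p .
\end{equation}

For $c\in R$ we have $c(x_1^n,x_2^n,x_3^n)\equiv c^n\pmod p$. Hence $Q^{[n]}$ has the same support as $Q$, and $S^{-1}(Q^{[n]})=(S^{-1}Q)^{[n]}$. By the first equation in (\ref{lift}), the action of $R$ on this module extends through $s$ to an action of $S^{-1}\tO$. Each $S^{-1}\tO_i$ is an Artinian local ring with maximal ideal generated by $p$, so its modules are sums of cyclic modules. Therefore $S^{-1}(Q^{[n]})\cong S^{-1}G$, where $G$ is a finite direct sum of modules $\tO_i/p^a\tO_i$. Clearing denominators gives a map $G\to Q^{[n]}$ which is an isomorphism at the generic point of every curve in the support. Its kernel and cokernel are finite.

By the second equation in (\ref{lift}), coarse-graining a summand $\tO_i/p^a\tO_i$ by $p^k$ is restriction of scalars along $\varphi^k$. The result is a projective $\tO_i/p^a\tO_i$-module of rank $p^k$. Such modules are determined by their reductions modulo $p$, hence by their rank and their determinant in the finite group $\operatorname{Pic}\cO_i$. Let $h$ be a common multiple of the orders of these groups, and put $G_0=G^h$. The sum of $h$ copies of any of these projective modules is free, so $G_0^{[p]}\cong G_0^{\,p}$. Moreover, $G^{[p^k]}\cong G_k\oplus G_0^{N_k}$ with $N_k=\lfloor(p^k-1)/h\rfloor$, where $G_k$ is a sum of a fixed number of projective modules of rank at most $h$.
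\end{proof}

The next result is the bifurcation for the underlying modules, with the pairings ignored.

\begin{proposition}\label{modules}
Let $M\in\cL$ be self-dual. There are powers $n,q$ of $p$ and an object $D\in\cL$ such that
\[
M^{[nq]}\simeq M^{[n]}\oplus D,\qquad D^{[p]}\simeq D^p,\qquad D^*\simeq D .
\]
\end{proposition}
\begin{proof}
We represent objects of the bounded derived category of $R$ by bounded complexes $C$ of projective modules, and put $\Phi(C)=\coker(C_1\to C_0)$. A null-homotopic map induces on these cokernels a map that factors through $C_{-1}$. So $\Phi$ is an additive functor to modules modulo projectives, and it commutes with coarse-graining. For a module $G$, let $G\langle i\rangle$ be $G$ placed in homological degree $i$. Then $\Phi(G\langle-2\rangle)$ is a second syzygy of $G$.

Splice a projective resolution of $M$ with the dual of a projective resolution of $M^*$. We obtain a complex $C$ with $\Phi(C)=M$. Up to the involution, its only homology modules are $H_{-2}=\Ext^1_R(M^*,R)$, which has dimension at most $1$, and $H_{-3}=\Ext^2_R(M^*,R)$, which is finite. Both are killed by a power of $p$. Apply Lemma~\ref{curve} to $H_{-2}$, and replace $M$ by the coarse-graining that it prescribes. Since $C$ has no homology above degree $-2$, we get a morphism $G\langle-2\rangle\to C$ whose cone $F$ has finite homology.

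The morphisms from a complex with finite homology to any bounded complex form a finite group, and there are finitely many $R$-modules of each finite order. Coarse-graining does not change the orders of the homology groups of $F$. By induction on their number, the complexes $F^{[p^k]}$ therefore lie in finitely many isomorphism classes.

Now $C^{[p^k]}$ is the fibre of a morphism
\[
F^{[p^k]}\longrightarrow (G_k\oplus G_0^{N_k})\langle-1\rangle .
\]
Its last $N_k$ components belong to an abelian group whose order is bounded by a number $r$ independent of $k$. If two components are equal, an elementary automorphism of $G_0^{N_k}$ replaces one of them by $0$. So we may assume that at most $r$ are nonzero. For large $k$ it follows that $C^{[p^k]}$ is the sum of $G_0^{N_k-r}\langle-2\rangle$ and one of finitely many complexes. Applying $\Phi$, we find
\[
M^{[p^k]}\simeq M_k\oplus D_0^{N_k-r},\qquad D_0=\Phi(G_0\langle-2\rangle)\in\cL,\qquad D_0^{[p]}\simeq D_0^p,
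\]
with $M_k$ in a finite list.

Choose $k<k'$ with $M_k=M_{k'}$ and $N_k\le N_{k'}$. Put $M'=M^{[p^k]}$, $b=p^{k'-k}$ and $D_1=D_0^{N_{k'}-N_k}$. Then $M'^{[b]}\simeq M'\oplus D_1$, and hence
\[
M'^{[b^3]}\simeq M'^{[b]}\oplus D_1^{b+b^2}.
\]
Since $M'$ and $M'^{[b]}$ are self-dual, we also have $M'\oplus D_1\simeq M'\oplus D_1^*$. As $M'$ is a summand of $M'^{[b]}$, we may exchange copies of $D_1$ for copies of $D_1^*$ in the last display, one at a time. The statement follows for $M'^{[b]}$, with $q=b^2$ and $D=(D_1\oplus D_1^*)^{(b+b^2)/2}$.
\end{proof}

\subsection{Coarse-graining of self-dual modules}

We now take the pairings into account. Let $M\in\cL$. The ring $\sEnd(M)$ is supported where $M$ is not locally free, so it is killed by a power of $p$. Each of the finitely many places at infinity of the curves in its support defines a nonzero valuation $\Lambda\to\Z$. Choose $z\in\Lambda$, $z\ne1$, outside the kernels of these valuations. Then every one of the curves is finite over $\F_p[z^{\pm1}]$. Thus $\sEnd(M)$ and $\sHom(M,M^*)$ are finitely generated over $\Z[z^{\pm1}]$, and hence over $\Z[t]$, where
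\[
t=z+z^{-1}.
\]

\begin{definition}
$\Sk(M)$ is the group of skew pairings on $M$, modulo those of the form $\psi-\psi^T$ where $\psi:M\to M^*$ factors through a free module.
\end{definition}

If a map $g:M'\to M$ is changed by a map $k$ that factors through a free module, the pullback $g^*\omega$ changes by $\psi-\psi^T+k^*\omega$, with $\psi(a,b)=\omega(ka,gb)$. This is zero in $\Sk(M')$ by Lemma~\ref{hyp}(3). So $\Sk$ is a contravariant functor on $\cL$. There are natural maps
\[
\res:\Sk(M)\to\sHom(M,M^*),\qquad \tr:\sHom(M,M^*)\to\Sk(M),
\]
given by $\res\omega=\omega$ and $\tr\psi=\psi-\psi^T$.

\begin{lemma}\label{finitekernel}
The kernel of $\res$ and the cokernel of $\tr$ are finite. The group $\Sk(M)$ is a finitely generated $\Z[t]$-module killed by a power of $p$.
\end{lemma}
\begin{proof}
Let $R^+$ be the subring fixed by the involution. It is Noetherian, $R$ is finite over it, and it is spanned by $1$ and the elements $\lambda+\bar\lambda$. It acts on $\Sk(M)$ by $(c\omega)(a,b)=\omega(a,cb)=\omega(ca,b)$, and $\Sk(M)$ is finitely generated for this action. For every $\lambda$, including $\lambda=1$, we have $(\lambda+\bar\lambda)\omega=\tr(\lambda\res\omega)$. So the kernel and the cokernel are finitely generated over a quotient of $\Z_2$. This proves the first claim, and finite generation over $\Z[t]$ follows from it. If $p^j$ is zero in $\sEnd(M)$, pulling back by $p^j$ shows that $p^{2j}$ kills $\Sk(M)$.
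\end{proof}

\begin{lemma}\label{split}
Let $(M,\omega)$ and $(M',\omega')$ be self-dual modules in $\cL$, and let $g:M'\to M$ satisfy $g^*\omega=\omega'$ in $\Sk(M')$. Then $M\sim M'\perp M''$ for a self-dual $M''\in\cL$. If $g$ is an isomorphism in $\cL$, then $M\sim M'$.
\end{lemma}
\begin{proof}
We have $\omega'-g^*\omega=\psi-\psi^T$ with $\psi(a,b)=\beta(b)(\alpha(a))$, for a free module $F$ and maps $\alpha:M'\to F$ and $\beta:M'\to F^*$. The map $(g,\alpha,\beta):M'\to M\perp H(F)$ preserves the pairings. Since $M'$ is self-dual, this map is injective and its image is an orthogonal summand. Let $M''$ be the complement. If $g$ is an isomorphism in $\cL$, then $M''\simeq0$, so $M''$ is projective.
\end{proof}

To count the pairings on a fixed module we need a finiteness statement, which we prove by Hermite's reduction.

\begin{lemma}\label{hermite}
Let $\Gamma$ be a $\Z[z^{\pm1}]$-algebra, finitely generated as a module and killed by a power of $p$, with an involution such that $\bar z=z^{-1}$. The units $u=\bar u$ of $\Gamma$ form finitely many classes under $u\mapsto\bar gug$, $g\in\Gamma^\times$.
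\end{lemma}
\begin{proof}
Let $I=\bar I$ be an ideal with $I^2=0$, and suppose that the lemma holds for $\Gamma/I$. Units lift, so every class contains an element $u+s$, with $u=\bar u$ in a fixed finite set of units and $s=\bar s\in I$. Taking $g=1+u^{-1}b$ with $b\in I$ changes $s$ by $b+\bar b$. The group $\{s\in I:s=\bar s\}/\{b+\bar b:b\in I\}$ is finitely generated over $\Z[t]$ and is killed by $2$ and by $t$, so it is finite. Hence the lemma holds for $\Gamma$.

We may therefore assume that $\Gamma$ has no nonzero nilpotent ideal. It is then an algebra over $E=\F_p[z^{\pm1}]$. Its $E$-torsion is a finite semisimple ideal, hence a direct factor, which we discard. So $\Gamma$ is an $E$-order in a semisimple algebra $\Gamma'$ over $\F_p(z)$.

Call \emph{hermitian module} a right $\Gamma$-module $Y$, free of finite rank over $E$, with a nondegenerate hermitian form $h:Y\times Y\to E$, antilinear in the first variable, such that $h(a\gamma,b)=h(a,b\bar\gamma)$. The form embeds $Y$ in its antilinear dual $Y^\vee$, and we call the index its \emph{discriminant}. We claim that there are finitely many hermitian modules of bounded rank and discriminant, up to isometry.

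The claim implies the lemma. By Galois descent, the centre of $\Gamma'$ is $Z^+\otimes_{\F_p(t)}\F_p(z)$, where $Z^+$ is its fixed subring. Take an $\F_p(t)$-linear form on $Z^+$ that is nonzero on each field factor, extend it to the centre, and compose it with the reduced trace. After scaling by an element of $\F_p[t]$, we get an $E$-linear map $\tau:\Gamma\to E$ that commutes with the involution, with $\tau(ab)$ symmetric and nondegenerate. The forms $\tau(\bar aub)$ make $\Gamma$ into hermitian modules with one and the same discriminant. Two of them are isometric exactly when the two units $u$ are in the same class.

We prove the claim by induction on the rank. It suffices to find in $Y\neq0$ a nonzero hermitian submodule $Y_1$ from a finite list. Indeed, let $Y_2$ be its orthogonal complement in $Y$. Then $Y/(Y_1\perp Y_2)$ embeds in $Y_1^\vee/Y_1$, so $Y_2$ has bounded discriminant, and $Y$ lies between $Y_1\perp Y_2$ and its dual.

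Suppose first that $h$ vanishes on a nonzero $\Gamma$-submodule $T$. We may take $Y/T$ torsion-free, so that
\[
0\to(Y/T)^\vee\to Y^\vee\to T^\vee\to0
\]
is exact. By the Jordan--Zassenhaus theorem \cite[(26.4)]{Reiner}, there are finitely many $E$-free $\Gamma$-modules of bounded rank. The groups $\Ext^1_\Gamma$ between them are finite, since $\Gamma'$ is semisimple, and $Y^\vee/Y$ has bounded order. So there is a nonzero $c\in\F_p[t]$, depending only on $\Gamma$ and the bounds, and a $\Gamma$-linear map $\sigma:T^\vee\to Y$ with $h(a,\sigma\xi)=c\,\xi(a)$ for $a\in T$. Define the $\Gamma$-linear map $\kappa:T^\vee\to T$ by $\zeta(\kappa\xi)=z\,h(\sigma\xi,\sigma\zeta)$, and put $\sigma'=ct\sigma-\kappa$. Then
\[
h(\sigma'\xi,\sigma'\zeta)=\big(c^2t^2-c^2t(z+z^{-1})\big)h(\sigma\xi,\sigma\zeta)=0,\qquad h(a,\sigma'\xi)=c^2t\,\xi(a).
\]
Thus $Y_1=T\oplus\sigma'T^\vee$ is determined up to isometry by the module $T$.

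Suppose next that there is no such $T$, so that $h$ is nondegenerate on every $\Gamma$-submodule. Let $\mathfrak o$ be the valuation ring of $\F_p(z)$ at $z=0$, with valuation $\nu$, and fix an $\mathfrak o$-order $\Gamma_0$ in $\Gamma'$. Choose a $\Gamma_0$-stable $\mathfrak o$-lattice $Y_0$ in $Y\otimes\F_p(z)$, and put $Y_\infty=\{a:h(a,Y_0)\subseteq\mathfrak o\}$. Together, $Y$, $Y_0$ and $Y_\infty$ define a vector bundle on the projective line.

Let $\Omega$ be the Gram matrix of an $E$-basis of $Y$, and let the columns of $g$ be a basis of $Y_0$. Then the columns of $(\bar\Omega\bar g)^{-T}$ are a basis of $Y_\infty$, and the bundle has degree $-\nu(\det g)+\nu(\det\Omega g)=\nu(\det\Omega)$. Since $\det\Omega$ is fixed by the involution, this is $-\frac12\log_p|Y^\vee/Y|$, which is bounded. By the Riemann--Roch theorem there is a nonzero $v\in Y\cap z^{-e}Y_0\cap Y_\infty$, with $e$ bounded.

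Let $\gamma$ run through a fixed set of $E$-generators of $\Gamma$. The valuations of $h(v,v\gamma)$ and of its conjugate $h(v,v\bar\gamma)$ are bounded below. Hence the Laurent polynomials $h(v,v\gamma)$ lie in a finite set. They determine the form $h(va,vb)$ on $\Gamma$, and $Y_1=v\Gamma$ is the quotient of $\Gamma$ by the radical of this form.
\end{proof}

\begin{proposition}\label{finiteforms}
The self-dual modules in one isomorphism class of $\cL$ fall into finitely many similarity classes.
\end{proposition}
\begin{proof}
Fix one of them, $(M,\omega_0)$. Adjunction for $\omega_0$ is an involution of $\Gamma=\sEnd(M)$ with $\bar z=z^{-1}$. Any other one gives, through an isomorphism in $\cL$, a class $\omega\in\Sk(M)$ with $\res\omega=\omega_0(\cdot,u\,\cdot)$ for a unit $u=\bar u$ of $\Gamma$. Changing the isomorphism replaces $u$ by $\bar gug$. By Lemma~\ref{hermite} we may take $u$ in a finite set, and then $\omega$ lies in a finite set by Lemma~\ref{finitekernel}. Two modules that give the same $\omega$ are similar by Lemma~\ref{split}.
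\end{proof}

Under repeated coarse-graining the underlying module grows by copies of $D$. The following two results show that these copies can be split off in hyperbolic pairs.

\begin{lemma}\label{zeros}
Given $r$, $n$ and $j$, the following holds for all large $N$. For any quadratic forms $f_1,\dots,f_r$ in $N$ variables over $\Z[t]$, there is an $N\times n$ matrix $B$ over $\Z[t]$, left invertible modulo $p^j$, such that all coefficients of the forms $f_i(By)$ are divisible by $p^j$.
\end{lemma}
\begin{proof}
Let $j=1$ and work over $\F_p[t]$. By the argument of Tsen and Lang, $r$ quadratic forms in $N'>4r$ variables have a common nontrivial zero. Namely, substituting polynomials of degree less than $s$ gives $2rs+O(1)$ quadratic equations in $N's$ unknowns over $\F_p$, and Chevalley's theorem applies for large $s$. Dividing by a common factor, we may take the zero to be primitive.

Suppose that all the forms vanish on a direct summand $T$ of rank $k<n$. The common orthogonal of $T$ for the polar forms is a direct summand that contains $T$ and has corank at most $rk$. If $N>4r+(r+1)n$, a complement of $T$ in it contains a primitive common zero, which we adjoin to $T$. This proves the case $j=1$.

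For $j>1$, first find a matrix with many columns that works modulo $p$. Divide the restricted forms by $p$ and apply the case $j-1$ to them. The product of the two matrices is left invertible modulo $p$, hence modulo $p^j$.
\end{proof}

\begin{proposition}\label{peel}
Let $M_0,D\in\cL$ with $D^*\simeq D$. There is a finite set $\mathcal F$ of self-dual modules such that every self-dual module $M\simeq M_0\oplus D^N$, for any $N\geq0$, is similar to $M_1\perp H(D)^s$ for some $M_1\in\mathcal F$ and $s\ge0$.
\end{proposition}
\begin{proof}
Choose $t$ for the module $D$, and choose $p^j$ that kills $\sEnd(D)$ and $\Sk(D)$. Let $\omega$ be the pairing of $M$, and let $\omega_{ik}$ be its components on $D^N$. A vector $v\in\Z[t]^N$ defines a morphism $v:D\to D^N\to M$, and
\[
v^*\omega=\sum_iv_i^2\,\omega_{ii}+\sum_{i<k}v_iv_k\tr\omega_{ik}\in\Sk(D).
\]
Expanding in a fixed finite set of $\Z[t]$-generators of $\Sk(D)$, we express this through a fixed number of quadratic forms in $v$. By Lemma~\ref{zeros} there is $N_0\ge4$, depending only on $D$, such that for $N\ge N_0$ we can find $v$ unimodular modulo $p^j$ with $v^*\omega=0$.

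This $v$ is a split monomorphism in $\cL$. Since $M$ is self-dual, there is $w:D^*\to M$ such that $\omega(va,w\xi)$ equals $\xi(a)$ up to a pairing that factors through a free module. Hence $(v,w)$ pulls $\omega$ back to the class of $H(D,\eta)$, with $\eta=w^*\omega$. Lemma~\ref{split} gives
\[
M\sim H(D,\eta)\perp M'',\qquad M''\oplus D^2\simeq M_0\oplus D^N .
\]

Next we cancel $D$, by the argument of \cite{Warfield}. The ring $\Gamma=\sEnd(D)$ is finite over the one-dimensional ring $\Z_{p^j}[t]$. By Bass's stable range theorem \cite[Ch.~V, \S3]{Bass}, in a unimodular row of length at least $3$ over $\Gamma$ one can add right multiples of any given entry to the others so that these alone form a unimodular row. Let $(a_0,a_1,\dots,a_N):M_0\oplus D^N\to D$ be a split epimorphism, with $N\ge3$. Then $(a_0b_0,a_1,\dots,a_N)$ is unimodular for some $b_0:D\to M_0$. Using elementary automorphisms of $M_0\oplus D^N$, we make $(a_1,\dots,a_N)$ unimodular, and then $(a_1,\dots,a_{N-1})$. We can now change $a_N$ into $1$ and clear all other entries. So the kernel is isomorphic to $M_0\oplus D^{N-1}$. Two applications give $M''\simeq M_0\oplus D^{N-2}$.

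Repeat the procedure until the exponent is below $N_0$. By Proposition~\ref{finiteforms}, what is left lies in finitely many similarity classes. By Lemmas~\ref{hyp}(1) and~\ref{finitekernel}, the summands $H(D,\eta)$ that were removed lie in finitely many isometry classes. By Lemma~\ref{hyp}(2), all but one summand of each class can be replaced by $H(D)$.
\end{proof}

Putting these results together, we obtain the flow of an arbitrary code.

\begin{theorem}\label{main}
Let $\cC$ be a three-dimensional code whose qudit dimensions are powers of the prime $p$. There are a power $q>1$ of $p$ and a CSS code $\cB$, also on qudits of $p$-power dimension, such that $\cA=\cC^{[q]}$ satisfies
\[
\cA^{[q]}\approx\cA\oplus\cB,\qquad \cB^{[p]}\approx\cB^{\,p}.
\]
In particular, $\cC$ is of finite type.
\end{theorem}
\begin{proof}
Write $\cC=\cC(M)$ for a lattice $M\in\cL$. Let $n$, $q_1$ and $D$ be given by Proposition~\ref{modules}; its proof gives $q_1>1$. Then
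\[
M^{[nq_1^k]}\simeq M^{[n]}\oplus D^{\theta_k(q_1)}\qquad(k\ge1).
\]
By Proposition~\ref{peel}, $M^{[nq_1^k]}\sim M_k\perp H(D)^{s_k}$ with $M_k$ in a finite set. There are $k<k'$ with $M_k=M_{k'}$ and $s_k\le s_{k'}$. Put $n_2=nq_1^k$, $q_2=q_1^{k'-k}$ and $D'=D^{s_{k'}-s_k}$. Then
\begin{equation}\label{flow}
M^{[n_2q_2]}\sim M^{[n_2]}\perp H(D').
\end{equation}

After adding a free summand to $D'$, the module $D'[1/p]$ is free, so we may assume $p^jR^r\subseteq D'\subseteq p^{-j}R^r$. Then $H(D')$ is a lattice in $V_r$ which contains $p^jR^{2r}$, and $\cB_0=\cC(H(D'))$ is a CSS code on qudits of dimension $p^{2j}$. The modules $D'^{[p]}$ and $D'^p$ become isomorphic after free summands are added. Such an isomorphism induces a block diagonal isometry between their hyperbolic lattices. Hence $\cB_0^{[p]}\approx\cB_0^p$ by Lemma~\ref{elementary}.

Let $\cA_0=\cC^{[n_2]}$. By (\ref{flow}) and Proposition~\ref{similar}, $\cA_0^{[q_2]}\approx\cA_0\oplus\cB_0\oplus\cU$, where $\cU$ has finite order and is fixed by coarse-graining. Iterating,
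\[
\cA_0^{[q_2^i]}\approx\cA_0\oplus\cB_0^{\theta_i(q_2)}\oplus\cU^i .
\]
Choose $i\geq1$ with $\cU^i\approx0$ and $q=q_2^i\ge n_2$, and coarse-grain this relation by $q/n_2$. We obtain $\cA^{[q]}\approx\cA\oplus\cB$, where $\cB$ is a stack of copies of $\cB_0$.
\end{proof}

The proof gives no explicit bound on $q$. A code with arbitrary qudit dimensions is the stack of its primary parts, and the theorem applies to each of them with its own scale factor.

Let $\cC_\ell$ be the image of $\cC$ on the torus of side $\ell$, and let $\kappa_\ell(\cC)=\frac12\log_p|\cC_\ell^\perp/\cC_\ell|$ be the logarithm of the dimension of its code space.

\begin{corollary}
In the situation of Theorem~\ref{main}, $\cA^{[q^k]}\approx\cA\oplus\cB^{\theta_k(q)}$ for all $k\ge1$, by $k$ rounds of the same two circuits. Moreover, there is $\ell_0$ such that
\[
\kappa_{q^k\ell}(\cA)=\kappa_\ell(\cA)+\theta_k(q)\,\kappa_\ell(\cB)
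\]
for all $k\ge1$ and all multiples $\ell$ of $\ell_0$.
\end{corollary}
\begin{proof}
Iterate $\cA^{[q]}\approx\cA\oplus\cB$ and $\cB^{[q]}\approx\cB^q$, and use Proposition~\ref{circuits}. Let $\ell_0$ be a value of $m$ that serves for both equivalences. The number $\kappa_\ell$ is additive, moves preserve it, and $\kappa_\ell(\cC^{[m]})=\kappa_{m\ell}(\cC)$.
\end{proof}

\section{Examples}

We write $x,y,z$ for the variables when $d=3$, and $x,y,z,w$ when $d=4$. Let $d=3$, and let $Q$ be an $R$-module of dimension at most $1$ killed by a power of $p$. A second syzygy $D$ of $Q$ gives a CSS code $\cC_Q=\cC(H(D))$. As in the proof of Theorem~\ref{main}, every decomposition of $Q^{[m]}$ gives a decomposition of $\cC_Q^{[m]}$.

For a first example with binary and quaternary parts, let $G=\Z_2[y^{\pm1}]\times\Z_4[x^{\pm1}]$, where the missing variables act trivially on each factor, and let
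\[
Q=\{(a\mid b)\in G: a(1)\equiv b(1)\!\!\pmod2\}.
\]
Write $a=a_0(y^2)+(y-1)a_1(y^2)$ and $b=b_0(x^2)+(x-1)b_1(x^2)$. The condition involves only $(a_0\mid b_0)$, so $Q^{[2]}\cong Q\oplus G$ and $G^{[2]}\cong G^2$. Therefore (\ref{haah}) holds with $\cA=\cC_Q$ and $\cB=\cC_G$. The code $\cC_G$ consists of layers of $\Z_2$ toric codes normal to the $y$ axis and layers of $\Z_4$ toric codes normal to the $x$ axis.

\bigskip
The module $Q=\Z_4[\Lambda]/(1+x+y,z-1)=\Z_4[x^{\pm1},(1+x)^{-1}]$ illustrates the power $n$ in Lemma~\ref{curve}. The Frobenius lift $\varphi(x)=x^2$ does not send $y=-1-x$ to $y^2$. It does send $y^2$ to $y^4$, because $(1+x^2)^2=(1+x)^4$ over $\Z_4$. Separating even and odd powers of $x$ gives $Q^{[4]}\cong(Q^{[2]})^2$.

\bigskip
We end with two codes that are not of finite type. For coprime $f,g\in\F_p[\Lambda]$, let $\cC_p(f,g)$ be the CSS code with two qudits of dimension $p$ per site generated by $(g,-f\mid0,0)$ and $(0,0\mid\bar f,\bar g)$. Its charge module is $\F_p[\Lambda]/(f,g)\oplus\F_p[\Lambda]/(\bar f,\bar g)$. The polynomial in the second code, and the determinant used with it, come from Katzman's example \cite{Katzman}. The statement concerns the equivalence $\approx$; we make no claim about circuits with arbitrary gates.

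\begin{proposition}\label{counter}
The following codes are not of finite type.
\begin{enumerate}
\item The three-dimensional code $\cC_2(1+x+y,z-1)\oplus\cC_3(1+x+y,z-1)$.
\item The four-dimensional qubit code $\cC_2(w-1,g)$, where $g=uv(u+v)(u+zv)$, $u=x-1$ and $v=y-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that a code with charge module $Q$ is of finite type, with factor $m$. After a common coarse-graining, the finitely many equivalences involved consist of moves. By Proposition~\ref{circuits}, there is $n$ such that all the modules $Q^{[N]}$, $N=nm^k$, are direct sums of members of one finite list. So, for any ideal $J$ of $R$, the modules $Q^{[N]}/JQ^{[N]}$ have finitely many associated primes altogether. The same holds for a direct summand of $Q$. Write $N=qN'$, where $q$ is a power of $p$ and $N'$ is prime to $p$.

In (1), choose $p\in\{2,3\}$ so that $m$ is not a power of $p$. Then $N'\to\infty$. Take $J=0$ and the summand $\F_p[x^{\pm1},(1+x)^{-1}]$, in which $y=-1-x$. The associated prime of its coarse-graining is the kernel of the map $\lambda\mapsto\lambda^N$ from $R$ to this domain. The Frobenius map is injective, so this is also the kernel for $N'$. The conjugates $\pm(1+\zeta x)^{N'}$ of $y^{N'}$, where $\zeta^{N'}=1$, are distinct. Hence $y^{N'}$ has degree $N'$ over $\F_p(x^{N'})$. This degree is determined by the prime, so infinitely many primes occur.

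In (2), let $Q=\F_2[\Lambda]/(w-1,g)$. If $m$ is not a power of $2$, apply the same argument to the component $z=(x-1)/(y-1)$, $w=1$. There $z^{N'}$ has degree $N'^2$ over $\F_2(x^{N'},y^{N'})$.

If $m$ is a power of $2$, then $N'$ is fixed and $q\to\infty$. Take $J=(x-1,y-1)$. By the Chinese remainder theorem, $Q^{[N]}/JQ^{[N]}=Q/(x^N-1,y^N-1)Q$ has the direct summand
\[
\F_2[z^{\pm1}][u,v]/(u^q,v^q,g),\qquad g=u^3v+(1+z)u^2v^2+zuv^3,
\]
on which $x^N$, $y^N$ and $w^N$ act trivially. For $q\ge4$, its homogeneous part of degree $q+1$ in $u,v$ is generated by the $q-2$ monomials $u^iv^{q+1-i}$ with $2\le i\le q-1$. The relations are the $q-2$ products $g\,u^av^{q-3-a}$ with $0\le a\le q-3$. Their matrix is tridiagonal, with $1+z$ on the diagonal and $1$ and $z$ beside it, so its determinant is $\theta_{q-1}(z)$. Hence, for every $\alpha\in\F_q\setminus\{0,1\}$, the maximal ideal of the point $(1,1,\alpha^N,1)$ is an associated prime. The map $\alpha\mapsto\alpha^N$ is at most $N'$ to one, so these primes are infinite in number as $q$ grows.
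\end{proof}

\end{document}
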